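# Delocalization and the local circular law for non-Hermitian random band matrices in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n\times n$ non-Hermitian random band matrices on a torus of dimension $d\ge2$ with at least $n^\tau$ nonzero entries per row, where $\tau>0$ is arbitrarily small. The entries may be real or complex, continuous or discrete. We prove that all bulk eigenvectors are completely delocalized and equidistributed, that the least singular value of $X-z$ is $n^{-1+o(1)}$, and that the circular law holds on every scale above the eigenvalue spacing. The key technical result is a local law at the hard edge, obtained by repeatedly resampling a fraction of the entries and comparing with a free model.

## 1. Introduction

A random band matrix couples only nearby sites of a lattice. Its eigenvectors may therefore be localized or extended, depending on the bandwidth and the dimension. For Hermitian Gaussian band matrices, delocalization was proved down to the conjectured exponent of the bandwidth by Yau and Yin [19] in dimension one, and by Dubova, K. Yang, F. Yang, Yau and Yin [5, 6] in higher dimensions. Erdős and Riabov [7] treated general entries in dimension one.

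For non-Hermitian matrices with iid entries, the circular law holds down to the scale $n^{-1/2+\varepsilon}$ [2], and the eigenvectors are delocalized [15]. Non-Hermitian band matrices are less well understood. Jain, Jana, Luh and O'Rourke [12] proved the global circular law for one-dimensional block band matrices of bandwidth $b\ge n^{32/33}\log n$. They showed that $s_n(X-z)\ge(3b)^{-25n/b}$ with probability $1-O(b^{-1/2})$, and conjectured that this bound can be greatly improved. After work of Tikhomirov [16] and Han [8, 9], the global law is now known for general doubly stochastic profiles under a continuity assumption on the entries (Han and Song [11]).

A global law says nothing about individual eigenvectors or small scales. The closest earlier result on these questions is the following.

**Theorem 1.1** (Han [10, Theorem 1.1]). *Let $X$ be the one-dimensional block band matrix of [12] with complex Gaussian entries, and let $b/\sqrt n\to\infty$. With high probability, every unit bulk eigenvector $\psi$ satisfies $\|\psi\|_\infty\le n^{-1/2+o(1)}$.*

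Han also determines the local eigenvalue statistics of this model. His proofs rest on exact Gaussian identities, and he lists non-Gaussian entries as an open question. Here we treat general entries in every dimension $d\ge2$.

### 1.1. The model and result

**Definition 1.2** (Band matrix). Partition $[n]$ into blocks indexed by $x\in(\mathbb Z/m\mathbb Z)^d$, with sizes $n_x\in[b,C_0b]$. Write $|i-j|$ for the graph distance between the blocks of $i$ and $j$. Let $S=(s_{ij})$ be a symmetric stochastic matrix, invariant under a transitive group of permutations of $[n]$, with
$$(C_0b)^{-1}\mathbf 1_{|i-j|\le1}\le s_{ij}\le C_0b^{-1}\mathbf 1_{|i-j|\le C_0}.$$
The *band matrix with atom variable $\xi$* is $X=(\sqrt{s_{ij}}\,\xi_{ij})$, where the $\xi_{ij}$ are iid copies of $\xi$.

This includes the $d$-dimensional version of the block model of [12]. It also includes the usual band matrix on $(\mathbb Z/N\mathbb Z)^d$, where $s_{ij}=(2W+1)^{-d}\mathbf 1_{\|i-j\|_\infty\le W}$ and $b\asymp W^d$. Let $P_x$ be the coordinate projection onto block $x$.

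**Theorem 1.3.** *Fix $d\ge2$ and $\tau,\kappa,\varepsilon\in(0,1)$. Let $\xi$ be a real or complex random variable with mean zero, unit variance and all moments finite. Let $b\ge n^\tau$. There is $c>0$ such that the following hold for large $n$.*

1. *For each fixed $p$, with probability at least $1-n^{-p}$, every unit left or right eigenvector $\psi$ of $X$ whose eigenvalue has modulus at most $1-\kappa$ satisfies*
$$\|\psi\|_\infty\le n^{-1/2+\varepsilon},\qquad \sum_x\Big|\|P_x\psi\|^2-\frac{n_x}n\Big|\le n^{-c}.$$
2. *For $|z|\le1-\kappa$ and all $s\ge0$,*
$$\mathbb P\big(s_n(X-z)\le s/n\big)\le n^\varepsilon\big(s+b^{-1/2}\big).$$
3. *Fix $\varphi\in C_c^2(\mathbb C)$. Let $n^{-1/2+\varepsilon}\le r\le1$, and suppose that $\varphi_r(z)=\varphi((z-z_0)/r)$ is supported in $\{|z|\le1-\kappa\}$. With probability at least $1-n^{-c}$,*
$$\Big|\frac1{nr^2}\sum_{j=1}^n\varphi_r(\lambda_j(X))-\frac1\pi\int\varphi\Big|\le n^{-c}.$$

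The exponents $-1/2$, $-1$ and $-1/2$ are optimal. For the least singular value, the matching upper bound follows from Theorem 2.1. Part 2 gives, in dimension $d\ge2$, a polynomial bound of the kind asked for in [12].

The theorem does not cover $d=1$, bandwidths below every power of $n$, or the spectral edge. We also do not identify the microscopic correlation functions.

### 1.2. Notation and overview

An event holds *with overwhelming probability* (w.o.p.) if its probability is $1-O(n^{-p})$ for every $p$. We write $Z\prec a$ or $Z=O_\prec(a)$ if $|Z|\le n^\gamma a$ w.o.p. for every $\gamma>0$. Here matrices are measured in operator norm and vectors in supremum norm. Estimates are uniform in indices and spectral parameters. By a net argument, resolvent bounds then hold for all such parameters simultaneously.

For a matrix, $\|\cdot\|_\infty$ is the $\ell^\infty\to\ell^\infty$ norm and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. The symbol $\operatorname{diag}$ takes a matrix to its diagonal, and a vector to a diagonal matrix. A matrix has *range* $r$ if, for all $\gamma,p>0$, its entries with $|i-j|\ge n^\gamma r$ are w.o.p. at most $n^{-p}$. We put $\operatorname{vol}(r)=b\min(r,m)^d$. Exponents denoted by $C$ depend only on $d$.

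Section 2 proves the local law by lowering the spectral scale $\eta$ in finitely many steps. Each step resamples a fraction of the entries and applies the comparison theorems of [1, 3] to the resampled part. Han [8] applied these theorems to band matrices in a single step. Our choice of scales is a discrete version of the method of characteristics [4, 18], and our Fock space calculations are in the spirit of Lehner [13].

The main difficulty is that the difference between the left and right resolvent diagonals is amplified at every step. We control it by combining an exact conservation law with spatial independence. Related cancellations appear in [5, 19].

Section 3 proves two operator norm estimates and deduces the least singular value bound. Section 4 completes the proof of Theorem 1.3. The appendix collects auxiliary results.

## 2. The local law

Index $\mathbb C^{2n}$ by two copies of $[n]$, and let $P_x$ act on both. Put $\sigma=I\oplus(-I)$, $Y=X-z$, and
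$$H=\begin{pmatrix}\eta&Y\\Y^*&-\eta\end{pmatrix},\qquad G=H^{-1},\qquad A=\frac{\eta}{YY^*+\eta^2},\qquad B=\frac{\eta}{Y^*Y+\eta^2}.$$
The matrix $G$ is Hermitian, $\|G\|\le1/\eta$, and its diagonal blocks are $A$ and $-B$. With $\mathbf A=A\oplus B$,
$$G^2=\frac{\mathbf A}\eta=\frac{\sigma G+G\sigma}{2\eta},\qquad |G|=\frac2\pi\int_0^\infty G\big(\sqrt{\eta^2+s^2}\big)^2\,ds.\tag{2.1}$$

Let $v>0$ solve $v((\eta+v)^2+|z|^2)=\eta+v$. Put $u=v/(\eta+v)$ and
$$M=\begin{pmatrix}v&-zu\\-\bar zu&-v\end{pmatrix}=\begin{pmatrix}\eta+v&-z\\-\bar z&-\eta-v\end{pmatrix}^{-1}.$$
For $|z|\le1-\kappa$ these functions are smooth up to $\eta=0$. When $\eta\le1$ we have $v\asymp1$ and $1-u\asymp\eta$. Finally, define
$$T_{ij}=|G_{ij}|^2,\qquad \mathbf S=\begin{pmatrix}0&S\\S&0\end{pmatrix},\qquad \Theta=\frac{1-u}{1-uS}\otimes\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$

Fix $\varepsilon\in(0,\tau)$ and a large constant $C_1=C_1(d)$. Set
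$$\mu=n^{-\varepsilon/2},\qquad \omega=\mu^{1/300},\qquad \rho=\mu^{1/C_1},\qquad \delta=\rho^{10}.$$

**Theorem 2.1.** *For every $\kappa>0$, uniformly in $|z|\le1-\kappa$ and $n^{-1+\varepsilon}\le\eta\le\rho^{-1}$:*

- *(a) $G_{ii}-M_{ii}\prec\delta$;*
- *(b) $\|P_xGP_x\|_{\rm HS}\prec b\sqrt\mu$;*
- *(c) if $\eta\le1$, then $G$ has range $\eta^{-1/2}$;*
- *(d) if $\eta\le\rho$, then $\|\eta T-v\Theta\|\prec\rho$.*

We may truncate $\xi$ at a suitable level $n^{o(1)}$, and then center and rescale it. This changes $X$ w.o.p. by at most $n^{-p}$, for every $p$. In proving Theorems 2.1 and 3.1 we therefore assume $|\xi|\le n^{o(1)}$. The matrix Bernstein inequality gives $\|X\|\prec1$.

### 2.1. Resampling

Fix $(z,\eta)$, with its values $u,v,M,\Theta$. Obtain $X'$ from $X$ by resampling each entry independently with probability $t=1-\lambda$. Then $X'$ has the law of $X$. Primes denote quantities built from $X'$ at $(z,\eta)$, and $\mathbb E'$ denotes expectation given $X$.

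Write $X'=\lambda X+W$. Given $X$, the entries of $W$ are independent and centered, with variances $ts_{ij}+t\lambda|X_{ij}|^2$. Put
$$\eta_0=\eta+(1-\lambda^2)v,\qquad L=\frac{\eta_0}\eta,\qquad G_0=H_0^{-1}=\begin{pmatrix}\eta_0&\lambda X-z\\(\lambda X-z)^*&-\eta_0\end{pmatrix}^{-1}.$$
Let $D=|G_0|^{1/2}$, $T_0=(|(G_0)_{ij}|^2)$ and $q=\operatorname{diag}(G_0-M)$. There are two cases.

*Initial case: $\eta\ge\rho^2$.* Take $\lambda=0$. Then $G_0=M$, $q=0$ and $L\lesssim\rho^{-2}$.

*Inductive case: $\eta<\rho^2$.* Choose $\lambda$ so that $L=\rho^{-1/C_1}$; then $t\asymp\eta_0$. Assume Theorem 2.1 for every $\kappa$ at all scales at least $L\eta$. One checks that
$$G_0=\lambda^{-1}G(z/\lambda,\eta_0/\lambda),\qquad M(z/\lambda,\eta_0/\lambda)=\lambda M.$$
Hence $q\prec\delta$, $G_0$ has range $\ell=\eta_0^{-1/2}$, and
$$\Xi:=\eta_0T_0-v\Theta_0\prec\rho,\tag{2.2}$$
where $\Theta_0$ is $\Theta$ with $u$ replaced by $u_0=\lambda^2u$.

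In both cases $t\lesssim\eta_0$ and $L^C\omega\le\delta^2$. In the inductive case we also have $L^C\rho^{1/2}\le n^{-c}$. Conditional estimates below are made on the event that $X$ satisfies the bounds of this subsection.

By (2.1), together with (a) and (b) at larger scales, $|G_0|_{ii}\prec1$ and $\|P_x|G_0|P_x\|_{\rm HS}\prec b\sqrt\mu$. Thus for every matrix $R$ with $\|R\|\le1$,
$$\begin{aligned}(DRD)_{ij}&\prec1,&\|P_xDRDP_y\|_{\rm HS}&\prec b\sqrt\mu,\\ \|DRDe_i\|^2&\prec\eta_0^{-1},&\|P_xDRDe_i\|^2&\prec b\sqrt\mu.\end{aligned}\tag{2.3}$$

Let $\mathbf W=\begin{pmatrix}0&W\\W^*&0\end{pmatrix}$, $\mathcal S[R]=\mathbb E'[\mathbf WR\mathbf W]$ and $\Sigma_{ij}=\mathbb E'|\mathbf W_{ij}|^2$. By Bernstein's inequality, $\Sigma-(1-\lambda^2)\mathbf S$ has operator norm and row sums $O_\prec(tb^{-1/2})$. The off-diagonal entries of $\mathcal S[R]$ are $\mathbb E'[\mathbf W_{ij}^2]R_{ji}$. Bounding them block by block in Hilbert–Schmidt norm gives
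$$\mathcal S[DRD]=\operatorname{diag}\big(\Sigma\operatorname{diag}(DRD)\big)+O_\prec(t\sqrt\mu\,\|R\|).\tag{2.4}$$
Since $\mathbf S\operatorname{diag}M=-v\operatorname{diag}\sigma$, it follows that
$$H_0+\mathcal S[G_0]+\mathbf W=H'+\Omega,\qquad \Omega=\operatorname{diag}(\Sigma q)+O_\prec(t\sqrt\mu).\tag{2.5}$$
Here $\Omega$ depends only on $X$, and $\|\Omega\|\prec\eta_0\delta_0$, where $\delta_0=\|q\|_\infty+\sqrt\mu$. In particular $\|\Omega\|\le\eta/8$.

Put $K=T_0\Sigma$ and $\mathcal K(R)=\mathcal S[G_0RG_0]$. The map $\mathcal K$ is completely positive, so its norm is $\|\mathcal K(I)\|$. By (2.1) and (2.4),
$$\|\mathcal K\|,\ \|K\|_\infty,\ \|K^{\mathsf T}\|_\infty\le1-\frac1{2L}.\tag{2.6}$$

### 2.2. Comparison with the free model

Let $\widetilde G=(H'+\Omega)^{-1}$ and $\widetilde T=(|\widetilde G_{ij}|^2)$. Note that $\|\widetilde G\|\le2/\eta$ for every value of $X'$. Let $G_{\rm free}$ be the inverse of the left side of (2.5), with $\mathbf W$ replaced by its free model (see Lemma A.2).

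**Proposition 2.2.** *The following hold in both cases.*

1. *$\widetilde G=D\,O_\prec(L^2)\,D$ and $\mathbb E'\widetilde G=G_0+D\,O_\prec(\omega)\,D$.*
2. *If $V$ is Hermitian, depends only on $X$, and satisfies $\|DVD\|\le1$, then*
$$\operatorname{diag}\widetilde G=\operatorname{diag}G_0+O_\prec(\omega),\qquad \operatorname{diag}(\widetilde GV\widetilde G)=(1-K)^{-1}\operatorname{diag}(G_0VG_0)+O_\prec(\omega).$$
3. *$\|\widetilde T-(1-K)^{-1}T_0\|\prec\omega/\eta_0$.*
4. *For coordinate projections $\chi_1,\chi_2$, we have $\|\chi_1\widetilde G\chi_2\|\prec\|\chi_1G_{\rm free}\chi_2\|+\omega/\eta_0$.*

*Proof.* **The free model.** On the full Fock space, the free model of $\mathbf W$ is $\mathfrak c+\mathfrak c^*$. Here $\mathfrak c$ is a sum of creation operators with matrix coefficients, and $\mathfrak c^*R\mathfrak c=\mathcal S[R]$ for every matrix $R$. Therefore
$$H_0+\mathcal S[G_0]+\mathfrak c+\mathfrak c^*=(H_0+\mathfrak c^*)G_0(H_0+\mathfrak c),\qquad (G_0\mathfrak c)^{*k}R(G_0\mathfrak c)^k=\mathcal K^k(R).$$
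By (2.6), the relevant Neumann series converge, and
$$G_{\rm free}=(1+G_0\mathfrak c)^{-1}G_0(1+\mathfrak c^*G_0)^{-1}.\tag{2.7}$$
For $k\ge1$,
$$\|D^{-1}(G_0\mathfrak c)^kD\|^2\lesssim\|D\,\mathcal K^{k-1}(\mathcal S[D^2])D\|\prec(1-1/2L)^{k-1}.$$
Hence $G_{\rm free}=D\,O_\prec(L^2)\,D$.

The vacuum expectations of $G_{\rm free}$ and $G_{\rm free}VG_{\rm free}$ are $G_0$ and $G_0\sum_{k\ge0}\mathcal K^k(V)G_0$. By (2.4) and (2.6), the diagonal of the latter is $(1-K)^{-1}\operatorname{diag}(G_0VG_0)+O_\prec(L^2\sqrt\mu)$.

**Part 1.** We apply Lemma A.2 to $\mathcal L=D(H'+\Omega)D$, whose random part is $D\mathbf WD$. By (2.3) and (2.4), its parameters satisfy $\mathfrak s\prec1$ and $\mathfrak r\prec b^{-1/2}$. For $\|N\|_{\rm HS}=1$,
$$\mathbb E'|\operatorname{tr}ND\mathbf WD|^2\prec\frac tb\sum_{|x-y|\le C_0}\|P_xDNDP_y\|_{\rm HS}^2\lesssim\frac tb\max_x\|P_xD\|^2\|D\|^2\prec\sqrt\mu.$$
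So $\mathfrak v\prec\mu^{1/4}$. Thus the spectrum of $\mathcal L$ lies within $O_\prec(\mu^{1/8})$ of the free spectrum. The expected resolvents at $iy$ differ by $O_\prec(\mu^{1/2}y^{-5})$. Taking $y=\mu^{1/100}$ proves part 1.

**Changing one entry.** If an entry $e$ of $X'$ is changed, the resolvent identity gives
$$\Delta_e\widetilde G=\sum_{k,l}\alpha^e_{kl}\,\widetilde G_{\cdot k}\widetilde G_{l\cdot}.\tag{2.8}$$
The indices $k,l$ run over the two sites of $e$. We have $\alpha^e_{kl}\prec b^{-1/2}$, and $\alpha^e_{kk}\prec L^2/b$. Consequently
$$\sum_e|\alpha_{kl}^e|^2\prec L^4w_{kl},\qquad w_{kl}:=b^{-1}\mathbf 1_{|k-l|\le C_0}.$$

**Part 2.** For $h\in\{0,\sqrt y\}$ put $R_h=(\mathcal L+hDVD-iy)^{-1}$. Formula (2.8) also holds for $DR_hD$, with $L^2$ replaced by $y^{-1}$. By (2.3),
$$t\sum_e|\Delta_e(DR_hD)_{ii}|^2\prec y^{-2}t\sum_{k,l}w_{kl}|(DR_hD)_{ik}|^2|(DR_hD)_{li}|^2\prec y^{-6}\sqrt\mu.$$
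Lemmas A.2 and A.3 now show that $(DR_hD)_{ii}$ is within $O_\prec(\mu^{1/5})$ of its free expectation. In both models,
$$R_h=\mathcal L^{-1}-h\mathcal L^{-1}DVD\mathcal L^{-1}+O_\prec(L^6y).$$
Comparing the two values of $h$ proves part 2.

**Part 3.** Take $V=\eta_0\operatorname{diag}\phi$ in part 2, and take conditional expectations. This bounds $\|\mathbb E'\widetilde T-(1-K)^{-1}T_0\|_\infty$ by $O_\prec(\omega/\eta_0)$. The matrix is symmetric, so the same bound holds in operator norm.

For the fluctuation, write $\Delta_e\widetilde T=Z_e+\overline{Z_e}+Q_e$. Here $Z_e=\overline{\widetilde G}\circ\Delta_e\widetilde G$, where $\circ$ is the entrywise product, and $(Q_e)_{ij}=|\Delta_e\widetilde G_{ij}|^2$. With $g_k=\operatorname{diag}(\widetilde G_{\cdot k})$ we have $Z_e=\sum\alpha^e_{kl}g_k\overline{\widetilde G}g_l^*$. By (2.3), $\sum_lw_{kl}g_l^*g_l\prec L^4\sqrt\mu$. Therefore
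$$\Big\|\sum_eZ_e^2\Big\|\prec L^C\sqrt\mu\,\Big\|\widetilde G^2\circ\overline{\widetilde G^2}\Big\|\le L^C\sqrt\mu\,\max_i(\widetilde G^4)_{ii}\prec\frac{L^{C}\sqrt\mu}{\eta_0^3}.$$
The row sums of each $Q_e$ are $O_\prec(L^C/(b\eta_0))$, and those of $\sum_eQ_e$ are $O_\prec(L^C/\eta_0^2)$. Thus $\|\sum_eQ_e^2\|\prec L^C/(b\eta_0^3)$. Also $\|\Delta_e\widetilde T\|\prec L^Cb^{-1/2}/\eta_0$. Lemma A.3 proves part 3.

**Part 4.** Put $E_j=\sqrt{\eta_0}\,\chi_jD$. The matrix
$$\begin{pmatrix}-hE_1^*E_1&\mathcal L\\\mathcal L&-hE_2^*E_2\end{pmatrix}$$
is singular exactly when $1/h$ is a singular value of $E_1\mathcal L^{-1}E_2^*=\eta_0\chi_1\widetilde G\chi_2$. Let $a=\eta_0\|\chi_1G_{\rm free}\chi_2\|+\omega$. For $0\le h\le1/(2a)$, the free version has inverse $O_\prec(L^4/\omega)$. By Lemma A.2 and a net in $h$, the random version is w.o.p. invertible for all these $h$. ∎

We return from $\widetilde G$ to $G'$ by a Neumann series:
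$$G'=\widetilde G+D\,O_\prec(L^C\delta_0)\,D=\widetilde G+\widetilde G\Omega\widetilde G+D\,O_\prec(L^C\delta_0^2)\,D.\tag{2.9}$$
By (2.3), this also gives $\|T'-\widetilde T\|\prec L^C\delta_0/\eta_0$.

### 2.3. The operator $(1-K)^{-1}$

In this subsection we are in the inductive case. By (2.2), both $K$ and $K^{\mathsf T}$ are within $O_\prec(\rho)$ of $K_0=(1-1/L)\Theta_0\mathbf S$ in operator norm. Direct calculation gives
$$\mathcal U:=(1-K_0)^{-1}=1+(L-1)\Theta\mathbf S,\qquad \mathcal U\Theta_0=L\Theta.\tag{2.10}$$
Fix an even integer $k_0\asymp L^{-36}/\eta_0$, and put $Q=S^{k_0}\oplus S^{k_0}$.

The next lemma turns the $\ell^2$ estimate (2.2) into an $\ell^\infty$ estimate.

**Lemma 2.3.** *Each of $(1-K)^{-1}$ and $(1-K^{\mathsf T})^{-1}$ has the form*
$$\mathcal N_1+L\mathcal N_2\Theta+\mathcal R,$$
*where the $\mathcal N_j$ have range $\ell$, $\|\mathcal N_j\|_\infty\prec1$, and $\|\mathcal R\|_\infty\prec L^C\rho$.*

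*Proof.* Let $K_1=u_0^{k_0}QK_0$, which is $K_0$ with its first $k_0$ random walk terms removed. Then $\|K-K_1\|\prec L^{-36}$ and $\|K-K_1\|_\infty\le2$.

Since $L$ is a fixed power of $n$, all but boundedly many terms of $\mathcal N_1=\sum_j(K-K_1)^j$ are negligible. Hence $\mathcal N_1$ has range $\ell$ and $\|\mathcal N_1\|_\infty\prec1$. Moreover,
$$(1-K)^{-1}=\mathcal N_1\big(1+K_1\mathcal U+K_1[(1-K)^{-1}-\mathcal U]\big),\qquad K_1\mathcal U=(L-1)u_0^{k_0}Q\mathbf S\Theta.$$

The matrix in square brackets has norm $O_\prec(L^2\rho)$ and range $L\ell$. By Lemma A.1, the rows of $K_1$ have $\ell^2$ norm $O(\operatorname{vol}(\sqrt{k_0})^{-1/2})$. Cauchy–Schwarz therefore bounds the $\ell^1$ norm of each row of $K_1[(1-K)^{-1}-\mathcal U]$ by
$$O_\prec\Big(L^2\rho\,\big(\operatorname{vol}(L\ell)/\operatorname{vol}(\sqrt{k_0})\big)^{1/2}\Big)=O_\prec(L^C\rho).$$
The proof for $K^{\mathsf T}$ is identical. ∎

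### 2.4. Proof of Theorem 2.1

The number of inductive steps is bounded independently of $n$. It therefore suffices to prove (a)–(d) for $G'$ in each of the two cases. Below, *cells* are boxes of blocks with sides between $R$ and $2R$. If $R>m$, the whole torus is one cell.

**Proof of (a).** Apply Proposition 2.2(2) with $V$ a multiple of $\Omega$. Together with (2.5) and (2.9), this gives
$$\operatorname{diag}(G'-M)=(1-K)^{-1}q+O_\prec(L^C\delta_0^2+\omega).$$
This settles the initial case. In the inductive case, Lemma 2.3 reduces the claim to $L\Theta q\prec\delta$.

Let $\bar q\in\mathbb R^n$ be the average of the two halves of $q$. Since $\operatorname{tr}G_0=\operatorname{tr}M=0$, we have the conservation law $\sum_j\bar q_j=0$. By transitivity, $\mathbb E\bar q_j=0$.

Take $R=n^\gamma\ell$, and resample all rows of $X$ in one cell. By the resolvent identity and the range of $G_0$, the change of $\bar q$ is negligible outside the union $\mathcal C$ of this cell and its neighbors. The change is $O_\prec(\delta)$ and sums to zero. For deterministic $\phi$, with mean $\phi_{\mathcal C}$ on $\mathcal C$, the change of $\langle\phi,\bar q\rangle$ is therefore
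$$O_\prec\Big(\delta\sum_{j\in\mathcal C}|\phi_j-\phi_{\mathcal C}|\Big).$$
Burkholder's inequality over the cells, Cauchy–Schwarz and the Poincaré inequality give
$$\langle\phi,\bar q\rangle^2\prec\delta^2\,bR^{d+2}\langle\phi,(1-S)\phi\rangle.$$
Take $\phi=S^ke_i$ and use Lemma A.1. As $\gamma$ is arbitrary,
$$(S^k\bar q)_i\prec\delta\min\big\{1,(\ell^2/k)^{1/2+d/4}\big\}.$$
Since $d\ge2$ and $L(1-u)\asymp\ell^{-2}$, we conclude that $L(1-u)\sum_ku^kS^k\bar q\prec\delta$, as required.

**Proof of (b).** In the initial case, $\|P_xG'P_x\|_{\rm HS}\lesssim\sqrt b/\eta$ suffices.

In the inductive case, (2.3), (2.9) and Proposition 2.2(1) reduce the claim to bounding the fluctuation of $P_x\widetilde GP_x$. Put $f_k=\|P_x\widetilde Ge_k\|^2$. By (2.8),
$$\|\Delta_eP_x\widetilde GP_x\|_{\rm HS}\prec L^4\sqrt{b\mu},\qquad t\sum_e\|\Delta_eP_x\widetilde GP_x\|_{\rm HS}^2\prec L^4t\|f\|_2^2.$$
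By Lemma A.3, it is enough to prove $L^4t\|f\|_2^2\prec b^2\mu$. We split $f$ into $Qf$ and $(1-Q)f$.

Since $\|f\|_1\prec L^4b/\eta_0$, Lemma A.1 and $d\ge2$ give
$$L^4t\|Qf\|_2^2\prec L^Cb^2\Big(\frac{\eta_0^{d/2-1}}b+\frac1{n\eta_0}\Big)\prec b^2\mu.$$

For the other part, let $\Gamma=\operatorname{diag}((1-Q)g)$ with $g$ real and $\|g\|_2=1$. Then
$$|\langle g,(1-Q)f\rangle|=|\operatorname{tr}\Gamma\widetilde GP_x\widetilde G|\prec L^4b\sqrt\mu\,\|D\Gamma D\|_{\rm HS}.$$
Write $\mathbf A_0=\eta_0G_0^2$. We have $\|(1-S^{k_0})^2(1-u_0)(1-u_0S)^{-1}\|\lesssim k_0\eta_0$. Applying (2.2) on each copy of $[n]$ gives
$$\operatorname{tr}\Gamma\mathbf A_0\Gamma\mathbf A_0\prec L^{-36}/\eta_0.$$
Split $|G_0|=N_1+N_2$ spectrally at the level $L^{-12}/\eta_0$. Then $0\le N_1\le L^{12}\mathbf A_0$ and $\|N_2\|\le L^{-12}/\eta_0$. It follows that
$$\|D\Gamma D\|_{\rm HS}^2\le\operatorname{tr}\Gamma N_1\Gamma N_1+2\|N_2\|\operatorname{tr}\Gamma^2|G_0|\prec L^{-12}/\eta_0.$$
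Hence $L^4t\|(1-Q)f\|_2^2\prec b^2\mu$, which proves (b).

**Proof of (c).** Let $\chi_1,\chi_2$ project onto sets at distance at least $R=n^\gamma\eta^{-1/2}$. Let $\chi_j^c$ project onto the complement of the $R/3$-neighborhood of the $j$th set. By (2.4),
$$\|\chi_j(G_0\mathfrak c)^k\chi_j^c\|^2=\|\chi_j^c\mathcal K^k(\chi_j)\chi_j^c\|\le\|\chi_j^c(1-K^{\mathsf T})^{-1}\chi_j\|_\infty+O_\prec(L\sqrt\mu).$$
In the inductive case, the first term is $O_\prec(L^C\rho)$ by Lemma 2.3. In the initial case it is negligible by Lemma A.1, because $(K^{\mathsf T})^k$ is $S^k$ tensored with a $2\times2$ matrix having row sums $u^k$.

The factor $G_0$ in (2.7) is negligible between the two neighborhoods. Thus (2.7), (2.9) and Proposition 2.2(4) give
$$\eta_0\|\chi_1G'\chi_2\|\prec L^{-d}n^{-c}.\tag{2.11}$$

We now improve this polynomial bound. Let $\widehat G$ be the resolvent of $X'$ at $(z,\eta_0)$. It has range $\eta_0^{-1/2}$. In the inductive case this is the hypothesis. In the initial case it follows from a Neumann series, since $\eta_0\asymp1$ and $\|X'\|\prec1$. Put $N=1-(\eta_0-\eta)\widehat G\sigma$. Then
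$$G'=N^{-1}\widehat G,\qquad N^{-1}=1+(\eta_0-\eta)G'\sigma.$$
The Neumann series for $N^{-1}$ shows that $G'$ has range $L\eta_0^{-1/2}$. So each cell of side $R$ interacts non-negligibly with $O(L^d)$ others.

Let $N'$ retain only the entries of $N^{-1}$ between equal or adjacent cells. By (2.11), $\|1-NN'\|\prec n^{-c}$. Hence
$$N^{-1}=N'\sum_j(1-NN')^j,$$
and all but boundedly many terms are negligible. So $G'$ has range $R$. Since $\gamma$ is arbitrary, (c) follows.

**Proof of (d).** We use Proposition 2.2(3) and (2.9).

In the initial case, decompose $\mathbb C^{2n}$ into vectors that are symmetric or antisymmetric under exchange of the two copies. On the first subspace, $(1-K)^{-1}T_0=u(1-uS)^{-1}$. On the second it equals $w(1+wS)^{-1}$, where $w=v^2-|z|^2u^2\in[-|z|^2,1]$. The latter operator is bounded by Lemma A.1. This proves (d) in the initial case.

In the inductive case, expanding around $K_0$ and using (2.10) gives
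$$\eta T'-v\Theta=L^{-1}\mathcal U\,\Xi\,\mathcal U+O_\prec(L^C(\rho^2+\delta)).\tag{2.12}$$
The matrix $\Xi$ is symmetric and has range $\ell$. By (2.1), $\Xi\mathbf 1\prec\delta$. We claim that, uniformly in real $\phi$,
$$|\langle\phi,\Xi\phi\rangle|\prec\rho\ell^2\mathcal E(\phi)+\delta\|\phi\|_2^2,\qquad \mathcal E(\phi):=\langle\phi,(1-\mathbf S)\phi\rangle.\tag{2.13}$$

Use cells $a$ of side $R=n^\gamma\ell$, each including both copies. Let $\bar\phi$ equal the mean $\phi_a$ of $\phi$ on each cell. The Poincaré inequality gives
$$\|\phi-\bar\phi\|_2^2+\operatorname{vol}(R)\sum_{a\sim a'}(\phi_a-\phi_{a'})^2\lesssim R^2\mathcal E(\phi).$$
Up to negligible errors, $\Xi$ couples only equal or adjacent cells. Subtracting the constant $\phi_a$ before evaluating on cell $a$ gives
$$\|\Xi\bar\phi\|_2\prec\rho R\,\mathcal E(\phi)^{1/2}+\delta\|\phi\|_2.$$
Finally,
$$\langle\bar\phi,\Xi\bar\phi\rangle=-\frac12\sum_{a,a'}\langle\mathbf 1_a,\Xi\mathbf 1_{a'}\rangle(\phi_a-\phi_{a'})^2+\sum_a\phi_a^2\langle\mathbf 1_a,\Xi\mathbf 1\rangle,$$
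and $\langle\mathbf 1_a,\Xi\mathbf 1_{a'}\rangle\prec\rho\operatorname{vol}(R)$. These estimates prove (2.13).

Substitute (2.10) into (2.12). All terms are $O_\prec(\rho)$, except possibly the one bounded by $L\|\Theta\mathbf S\,\Xi\,\mathbf S\Theta\|$. The spectral theorem gives $\mathcal E(\mathbf S\Theta\phi)\lesssim\eta\|\phi\|_2^2$. By (2.13), that term is $O_\prec(L\rho\ell^2\eta+L\delta)=O_\prec(\rho)$. This proves (d) and the theorem. ∎

## 3. Least singular value

The local law bounds eigenvectors from above. For the least singular value we also need their mass on a block to be bounded from below. This comes from the second estimate of the next theorem. The first estimate is used in Section 4.

Let $F=\begin{pmatrix}0&I\\0&0\end{pmatrix}$ and $c_x=\operatorname{tr}(P_xB)/\operatorname{tr}B$.

**Theorem 3.1.** *Let $\varepsilon\le\tau/100$. In the range of Theorem 2.1,*
$$\big\||G|^{1/2}F|G|^{1/2}\big\|\prec\rho^{-1}\eta^{-1/2}.\tag{3.1}$$
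*At $\eta=n^{-1+\varepsilon}$,*
$$\frac nb\sum_x\big\|\eta^2B(P_x-c_x)B\big\|_{\rm HS}^2\prec n^{-\tau/10}.\tag{3.2}$$

### 3.1. Propagation of operator norms

We first record an implication, valid for $\eta\le1$:
$$\sup_{\eta\le\eta_1\le1}\sqrt{\eta_1/\eta}\,\big\|\mathbf A(\eta_1)^{1/2}V\mathbf A(\eta_1)^{1/2}\big\|\prec\theta\quad\Longrightarrow\quad\big\||G|^{1/2}V|G|^{1/2}\big\|\prec\theta.\tag{3.3}$$
Indeed, $\|H\|\prec1$, so up to a factor $O_\prec(1)$ the matrix $|G|$ is bounded by the sum of $\mathbf A(\eta_1)$ over dyadic $\eta_1\in[\eta,1]$. The cross terms are handled by the inequality $\mathbf A(\eta_1)\le(\eta_2/\eta_1)\mathbf A(\eta_2)$ for $\eta_1\le\eta_2$.

**Lemma 3.2.** *Consider the inductive case of Section 2.1. Let $V$ depend only on $X$ and be supported on one of the four $n\times n$ blocks. If*
$$\|DVD\|\prec\theta,\qquad \operatorname{diag}(G_0VG_0)\prec\theta/L,$$
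*then $\|\mathbf A'^{1/2}V\mathbf A'^{1/2}\|\prec\sqrt L\,\theta$.*

*Proof.* Let $\alpha,\beta\in\{\pm1\}$ be the signs with $\sigma V=\alpha V$ and $V\sigma=\beta V$. For $0\le\zeta\le\zeta_0=n^{-\gamma}/(\sqrt L\,\theta)$, put
$$\mathbf H_\zeta=\begin{pmatrix}\alpha H_0&\zeta V\\\zeta V^*&\beta H_0\end{pmatrix},\qquad\mathbf G_\zeta=\mathbf H_\zeta^{-1}.$$
We use the noise $\alpha\mathbf W\oplus\beta\mathbf W$, and again write $\mathcal S$ for its covariance map. It acts on each block as plus or minus the previous map.

Expand $\mathbf G_\zeta$ and $\mathbf G_\zeta^2$ to first order in $\zeta$. The remainders have the form $(D\oplus D)R(D\oplus D)$, with $\|R\|\prec n^{-2\gamma}/L$ and $\|R\|\prec n^{-2\gamma}/(L\eta_0)$ respectively. By (2.1), the diagonals of $G_0^2VG_0$ and $G_0VG_0^2$ are bounded by $\eta_0^{-1}|\operatorname{diag}(G_0VG_0)|$. Thus (2.4) gives, w.o.p.,
$$\|\mathcal S[\mathbf G_\zeta]-\mathcal S[\mathbf G_0]\|\le\eta/8,\qquad\|\mathcal S[\mathbf G_\zeta^2]\|\le1-\frac1{4L}.$$

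The factorization (2.7) and the spectral comparison in Proposition 2.2(1) now apply, with $\mathbf G_\zeta$ in place of $G_0$ and $D\oplus D$ in place of $D$. Using a net in $\zeta$, we find that w.o.p. the matrix
$$\begin{pmatrix}\alpha H'&\zeta V\\\zeta V^*&\beta H'\end{pmatrix}+\Omega_\zeta$$
is invertible for all $\zeta\in[0,\zeta_0]$. Here $\Omega_\zeta$ is Hermitian and continuous in $\zeta$, with $\|\Omega_\zeta\|\le\eta/4$.

At $\zeta=0$ this matrix has $2n$ positive eigenvalues, so it also has $2n$ at $\zeta_0$. Replacing $\Omega_{\zeta_0}$ by $\eta/4$ cannot decrease that number. After the replacement, the $2n$ coordinates not touched by $V$ carry the block $-\frac34\eta I$. Its Schur complement must therefore be positive definite.

The off-diagonal block of the Schur complement is $\zeta_0V$. Each of its diagonal blocks is either
$$\tfrac54\eta+\tfrac4{3\eta}Y'Y'^*\le\tfrac43A'^{-1}$$
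or the analogous matrix for $B'$. Hence $\zeta_0\|\mathbf A'^{1/2}V\mathbf A'^{1/2}\|\le4/3$. Since $\gamma$ is arbitrary, the lemma follows. ∎

### 3.2. Proof of Theorem 3.1

**Proof of (3.1).** The bound is trivial for $\eta\ge\rho^2$. Suppose it holds at all scales at least $\eta_0$, for every $\kappa$, and put $\theta=\rho^{-1}\eta_0^{-1/2}$.

By (2.3), the second derivatives of $(G_0)_{ii}$ with respect to the shift $z$ are $O_\prec(\theta^2)$. Combining Theorem 2.1(a) with a finite difference of step $\sqrt\delta/\theta$ gives
$$(G_0FG_0)_{ii}=\partial_z(G_0)_{ii}\prec1+\sqrt\delta\,\theta\prec\theta/L.$$
Lemma 3.2 and (3.3) complete the induction.

**Proof of (3.2).** Let $g_x$ be iid real standard Gaussians, independent of $X$ and $X'$. Put
$$\Phi=\sqrt{n/b}\sum_xg_xP_x,\qquad c(\eta)=\frac{\operatorname{tr}\Phi B}{\operatorname{tr}B},\qquad V_\eta=0\oplus(\Phi-c(\eta)).$$
Set $\theta(\eta)=\rho^{-2}(n^{1-\tau/8}/\eta)^{1/2}$. We prove by induction that, for $n^{-1+\varepsilon}\le\eta\le1$,
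$$\|\mathbf A^{1/2}V_\eta\mathbf A^{1/2}\|\prec\theta(\eta),\qquad\operatorname{diag}(GV_\eta G)\prec\rho\,\theta(\eta).\tag{3.4}$$

We first show that the first bound, if known at all scales $\eta_1\ge\eta$, implies
$$\||G|^{1/2}V_\eta|G|^{1/2}\|\prec\theta(\eta).\tag{3.5}$$
At small scales $\eta$, the local law gives $\operatorname{tr}B(\eta/4)\sim\operatorname{tr}B(\eta)$. This is impossible if $s_n(Y)\ge\eta$. So w.o.p. $\|B(\eta)\|\ge1/(2\eta)$ throughout our range. Using $B(\eta)\le(\eta_1/\eta)B(\eta_1)$, we deduce
$$|c(\eta_1)-c(\eta)|\prec\eta_1\theta(\eta_1).$$
Thus (3.3) applies to $V_\eta$ and gives (3.5).

Now let $\eta\ge n^{-1+\tau/2}$. Theorem 2.1(b), with $\tau/2$ in place of $\varepsilon$, gives $\|P_xBP_x\|\prec bn^{-\tau/8}$. The norm bound for matrix Gaussian series [17] yields
$$\|B^{1/2}\Phi B^{1/2}\|^2\prec\frac nb\max_x\|P_xBP_x\|\,\|B\|\prec\rho^4\theta(\eta)^2.$$
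Also $c(\eta)\prec1$. So the first bound in (3.4), and hence (3.5), holds with an extra factor $\rho^2$. This implies the second bound in (3.4).

For smaller $\eta$, perform the inductive step conditionally on $g$. Let $V$ be the matrix $V_{\eta_0/\lambda}$ built from $X$ at $z/\lambda$, and let $\theta_0=\theta(\eta_0)$. By (3.4), (3.5) and Lemma 3.2,
$$\|\mathbf A'^{1/2}V\mathbf A'^{1/2}\|\prec\theta(\eta).$$
Put $y=\operatorname{diag}(G_0VG_0)$. Its entries sum to $\operatorname{tr}VG_0^2=0$. Since $d\ge2$, we have $\eta_0\le b/n\le m^{-2}$. The spectral gap in Lemma A.1 therefore gives
$$L\Theta y\prec\eta_0m^2\|y\|_\infty\prec\rho\theta_0.$$
Proposition 2.2(2), Lemma 2.3 and (2.9) now imply $\operatorname{diag}(G'VG')\prec\rho\theta_0$.

Taking the trace and using (2.1), we see that the new centering constant differs from the old one by $O_\prec(\eta\rho\theta_0)$. This change affects both quantities in (3.4) by $O_\prec(\rho\theta_0)$. The induction is complete.

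At $\eta=n^{-1+\varepsilon}$, we obtain
$$\|\eta^2B(\Phi-c(\eta))B\|_{\rm HS}^2\prec\eta^4\theta(\eta)^2\|B\|\operatorname{tr}B\prec\rho^{-4}n^{2\varepsilon-\tau/8}\le n^{-\tau/10}.$$
The matrix $\Phi-c(\eta)$ is linear in $g$. Averaging over $g$ proves (3.2). ∎

### 3.3. Proof of Theorem 1.3(2)

We use the reduction to distances of Rudelson and Vershynin [14]. Apply the preceding results with a parameter $\varepsilon_1\le\min(\varepsilon,\tau)/100$, at $\eta=n^{-1+\varepsilon_1}$. We may assume $s\le n^{-\varepsilon}$.

For each $i$, choose a unit vector $\psi^{(i)}$ annihilated by all rows of $Y$ except row $i$, as a function of those rows. Let $\mathcal F_i$ be the event that
$$|(Y\psi^{(i)})_i|\le\frac{2s}{\sqrt n},\qquad\|\psi^{(i)}\|_\infty\le n^{-1/2+\varepsilon_1},\qquad\sum_js_{ij}|\psi^{(i)}_j|^2\ge\frac{c}n.$$
The last two conditions do not involve row $i$. Apply the Berry–Esseen theorem to the real or imaginary part of $(Y\psi^{(i)})_i$, whichever has the larger conditional variance. This gives
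$$\mathbb P(\mathcal F_i)\lesssim s+n^{\varepsilon_1}b^{-1/2}.\tag{3.6}$$

Suppose $s_n(Y)\le s/n$, and let $\phi$ be a corresponding unit left singular vector. Then $|\phi_i|^2\le2\eta A_{ii}\prec\eta$. So w.o.p. at least $n^{1-2\varepsilon_1}$ indices satisfy $|\phi_i|^2\ge1/(2n)$. For each such index, $\psi=\psi^{(i)}$ satisfies $Y\psi=ae_i$, where
$$|a|\le s_n(Y)/|\phi_i|\le2s/\sqrt n.$$
We have
$$\psi=\eta B\psi+a(Y^*Y+\eta^2)^{-1}Y^*e_i.$$
The last term is $a$ times part of a column of $G$. Its entries are $O_\prec(sn^{-1/2})$, and its norm is $O_\prec(s)$. Also $|(\eta B\psi)_j|^2\le\eta B_{jj}\prec\eta$. This proves the second condition in $\mathcal F_i$.

By Theorem 2.1(a), $c_x\asymp b/n$. By (3.2), the blocks with $\|\eta^2B(P_x-c_x)B\|>c_x/4$ contain $O_\prec(n^{1-\tau/10})$ indices in total. On every other block,
$$\|P_x\eta B\psi\|^2\ge c_x\big(\|\eta B\psi\|^2-\tfrac14\big)\ge c_x/2.$$
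If $i$ lies in such a block, the third condition in $\mathcal F_i$ follows.

Thus, outside an event of probability $O(n^{-p})$, the inequality $s_n(Y)\le s/n$ forces at least $n^{1-2\varepsilon_1}/2$ of the events $\mathcal F_i$ to occur. Markov's inequality and (3.6) finish the proof. ∎

## 4. Proof of Theorem 1.3

Part 2 was proved above. For the remaining parts we may decrease $\varepsilon$, so assume $\varepsilon\le\tau/100$. Set $\eta=n^{-1+\varepsilon}$.

### 4.1. Eigenvectors

Theorem 2.1(a) and (3.2) hold simultaneously for all $|z|\le1-\kappa$. If $X\psi=z\psi$, then $\eta B\psi=\psi$. Hence $|\psi_i|^2\le\eta B_{ii}\prec\eta$.

By (3.2) and Cauchy–Schwarz,
$$\sum_x\big|\|P_x\psi\|^2-c_x\big|\prec n^{-\tau/20}.$$
Theorem 2.1(a) gives $c_x=(n_x/n)(1+O_\prec(\delta))$. This proves part 1 for right eigenvectors. For left eigenvectors, apply the same argument to $X^*$.

### 4.2. The local circular law

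Put $f_\eta(z)=\log\det(YY^*+\eta^2)$. Then
$$\Delta f_0=4\pi\sum_j\delta_{\lambda_j},\qquad\Delta f_\eta=4\operatorname{tr}AB,\qquad\partial_\eta f_\eta=2\operatorname{tr}A.$$
The deterministic function $U_\eta=-\log u-v^2$ satisfies $\partial_\eta U_\eta=2v$. Its Laplacian is $4+O(\eta)$ for small $\eta$, and $O(\eta^{-2})$ for large $\eta$.

For $\eta_1\in[\eta,\rho^{-1}]$, let $g(z)=n^{-1}\operatorname{tr}A(\eta_1)-v(\eta_1)$ and $\theta=\rho^{-1}\eta_1^{-1/2}$. We have $g\prec\delta$. By (3.1), the third derivatives of $g$ are $O_\prec(\theta^3)$. Finite differences of step $\delta^{1/3}/\theta$ give
$$\Delta g\prec\delta^{1/3}\theta^2\le\rho/\eta_1.$$
Integrate this from $\eta$ to $\rho^{-1}$, and use $\operatorname{tr}AB\le n\rho^2$ at the upper endpoint. We obtain
$$\Delta f_\eta=4n(1+O_\prec(\rho)).\tag{4.1}$$

It remains to bound $h=f_\eta-f_0\ge0$. Cover the support of $\varphi_r$ by $O(n^{\tau/5})$ disks of radius $r'=rn^{-\tau/10}$. By part 2, with probability $1-n^{-c}$ we have $s_n(X-w)\ge n^{-2}$ at all their centers $w$. On that event,
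$$h(w)=\sum_j\log\Big(1+\frac{\eta^2}{s_j(X-w)^2}\Big)\lesssim(\log n)\,\eta\operatorname{tr}A\prec n\eta.$$
By (4.1), $\Delta h\le5n$ as distributions. Hence the mean of $h$ over each disk is at most $h(w)+O(nr'^2)$. It follows that
$$\Big|\int h\,\Delta\varphi_r\Big|\prec n\eta+nr'^2\le nr^2\big(n^{-\varepsilon}+n^{-\tau/5}\big).$$
Combining this with (4.1) and the identity $4\pi\sum_j\varphi_r(\lambda_j)=\int f_0\,\Delta\varphi_r$ proves part 3. ∎

## Appendix A. Auxiliary tools

**Lemma A.1** (Random walk estimates). *We have $S\ge-1+c$. On a box $\mathcal C$ of side $O(R)$, both $S$ and $\mathbf S$ satisfy the Poincaré inequality*
$$\sum_{i\in\mathcal C}|\phi_i-\phi_{\mathcal C}|^2\lesssim R^2\sum_{i,j\in\mathcal C}s_{ij}|\phi_i-\phi_j|^2.$$
*For $k\ge1$,*
$$(S^k)_{ij}\lesssim\operatorname{vol}(\sqrt k)^{-1},\qquad((1-S)S^{2k})_{ii}\lesssim b^{-1}k^{-1-d/2},$$
$$(S^k)_{ij}\le2e^{-c|i-j|^2/k},\qquad\|S^k-n^{-1}\mathbf 1\mathbf 1^{\mathsf T}\|\le e^{-ck/m^2}.$$

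*Proof.* The matrix $S$ dominates entrywise a constant multiple of block averaging. This gives $S\ge-1+c$. The lower bound on $s_{ij}$ reduces the Poincaré inequality to the usual one for boxes in $\mathbb Z^d$, and the spectral gap follows.

For small $a$, partition the torus into boxes of side $c/\sqrt a$. The Poincaré inequality shows that $1-S$ has $O((n/b)a^{d/2})$ eigenvalues in $(0,a]$. Also $\operatorname{tr}S^2\lesssim n/b$. By transitivity, diagonal entries of functions of $S$ equal normalized traces. This gives the first two estimates for $S^k$. The Gaussian bound is the Carne–Varopoulos inequality. ∎

Let $\mathcal L=Z_0+\sum_eZ_e$ be an $N\times N$ Hermitian matrix, where $Z_0$ is deterministic and the $Z_e$ are independent, Hermitian and centered. Put
$$\mathfrak s^2=\|\mathbb E(\mathcal L-Z_0)^2\|,\qquad\mathfrak v^2=\|\operatorname{Cov}(\mathcal L)\|,\qquad\mathfrak r=\operatorname{ess\,sup}\max_e\|Z_e\|,$$
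where $\operatorname{Cov}(\mathcal L)$ is the covariance matrix of the entries. Write the Gaussian matrix with the same mean and covariance as $Z_0+\sum_ag_aA_a$. The *free model* is $\mathcal L_{\rm free}=Z_0\otimes1+\sum_aA_a\otimes s_a$, where the $s_a$ are free standard semicircular elements.

**Lemma A.2** (Combining [1, Section 2] and [3, Section 2.2]). *For $p\ge\log N$, with probability at least $1-2Ne^{-p}$, the spectrum of $\mathcal L$ lies within*
$$O\big((\mathfrak v\mathfrak s)^{1/2}p^{3/4}+\mathfrak v\,p^{1/2}+\mathfrak r^{1/3}\mathfrak s^{2/3}p^{2/3}+\mathfrak r\,p\big)$$
*of the spectrum of $\mathcal L_{\rm free}$. For $y>0$,*
$$\big\|\mathbb E(\mathcal L-iy)^{-1}-\mathbb E_{\rm free}(\mathcal L_{\rm free}-iy)^{-1}\big\|\lesssim\frac{\mathfrak v^2\mathfrak s^2}{y^5}+\frac{\mathfrak r\mathfrak s^2+\mathfrak r^3\log N}{y^4}.$$
*Here $\mathbb E_{\rm free}$ is the entrywise trace, or equivalently the vacuum expectation.*

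**Lemma A.3** (Concentration under resampling). *Fix $X$, and let $X'$ be as in Section 2.1. Let $f(X')$ be a Hermitian matrix of polynomially bounded dimension and norm. Let $\Delta_{e,y}f$ be the change of $f$ when entry $e$ is replaced by an admissible value $y$. Suppose that $a$ is bounded below by a power of $n$ and*
$$\sup_{e,y}\|\Delta_{e,y}f\|\prec a,\qquad\sup_{(y_e)}\Big\|t\sum_e(\Delta_{e,y_e}f)^2\Big\|\prec a^2.$$
*Then $f-\mathbb E'f\prec a$. The same holds for scalar or vector-valued $f$, with Euclidean norms.*

*Proof.* Reveal the entries of $X'$ in a uniformly random order, and consider the Doob martingale of $f$. Its increments have a predictable bound $O_\prec(a)$.

Suppose that $k$ entries remain and that $e$ is revealed next. This entry equals $X_e$ unless it was resampled. By Jensen's inequality, the conditional variance of the increment is at most the conditional expectation of
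$$2t\big[(\Delta_{e,y}f)^2+(\Delta_{e,X_e}f)^2\big],$$
where $y$ is a fresh sample. Averaging over $e$ gives $O_\prec(a^2/k)$. The predictable variation is therefore $O_\prec(a^2)$, and the matrix Freedman inequality [17] applies. For vectors, use the Hermitian dilation. ∎
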